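\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Sym}[1]{\mathbb{S}^{#1}}
\newcommand{\Psd}[1]{\mathbb{S}_+^{#1}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\sxc}{sxc}

\title{Polygons with Optimally Small Semidefinite Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A projection of a polytope with $r$ facets has at most $2^r$ vertices. Fawzi and Safey El Din proved that a projection of a spectrahedron of size~$r$ has at most $2^{r^2}$ vertices, where a vertex is a point whose normal cone is full-dimensional. They asked whether a quadratic exponent can occur, and whether the exponent becomes linear when the projection is a polytope.

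We settle both questions. For every $N \geq 3$, we construct a convex $N$-gon with a semidefinite lift of size $O(\sqrt{\log N})$, which is the least possible order. We also describe explicit spectrahedra of size $4m$ with at least $2^{m^2-1}$ vertices.

Our polygons can be chosen so that all of their linear lifts have size $\Omega(\sqrt{N/\log N})$. Hence, among polytopes with a semidefinite lift of size~$r$, both the largest number of vertices and the largest linear extension complexity are $2^{\Theta(r^2)}$.
\end{abstract}

\maketitle

\section{Introduction}

Adding variables is one of the basic ways to shorten the description of a feasible region. In linear programming, a \emph{linear lift} of size~$r$ of a polytope~$P$ is a polytope with $r$ facets that has $P$ as an affine image, and the least size of such a lift is the \emph{extension complexity} $\xc(P)$. Distinct vertices of~$P$ come from distinct faces of the lift. Thus, as observed by Goemans~\cite{Goemans}, a polytope with $N$ vertices satisfies
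\begin{equation}
\label{eq:goemans}
\xc(P) \geq \log N;
\end{equation}
all our logarithms are binary. Regular polygons attain this bound up to a constant factor~\cite{BTN,FRT}.

In semidefinite programming, polytopes are replaced by spectrahedra. A \emph{spectrahedron} of size~$r$ is the intersection of an affine subspace with the cone $\Psd{r}$ of real positive semidefinite matrices of order~$r$. It is a \emph{semidefinite lift} of each of its affine images, and we denote by $\sxc(P)$ the least size of a semidefinite lift of~$P$. A spectrahedron may have infinitely many faces, so the proof of~\eqref{eq:goemans} does not carry over. Nevertheless, it has only finitely many \emph{vertices}, i.e., points with a full-dimensional normal cone. For instance, the elliptope $\{X \in \Psd{r} : X_{11} = \dots = X_{rr} = 1\}$ has $2^{r-1}$ of them~\cite{LP}.

Fawzi and Safey El Din~\cite{FS} proved that a convex body with a semidefinite lift of size~$r$ has at most $2^{r^2}$ vertices. For a polytope with $N$ vertices, this reads
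\begin{equation}
\label{eq:fs}
\sxc(P) \geq \sqrt{\log N}.
\end{equation}
They asked~\cite[Section~5]{FS} whether \eqref{eq:fs} can be improved for polytopes, in particular to $\log N$. They also asked whether any spectrahedron, or any projection of one, has $2^{\Omega(r^2)}$ vertices. The most recent progress is due to Bhardwaj~\cite{Bhardwaj}, who lowered the exponent for polytopes to $(\frac12\log 3 + o(1))r^2$. He also proved that $N \leq 3^{rk}$ if the vertices are represented by matrices of rank at most~$k$, so that a bound of order $\log N$ does hold when these ranks are bounded. On the side of constructions, the regular $2^n$-gon has a semidefinite lift of size $O(n)$, even an equivariant one~\cite{FSPpolygons}. We know of no earlier family of polytopes with $\sxc(P) = o(\log N)$.

In this paper, we prove that \eqref{eq:fs} is tight up to a constant factor, for every~$N$ and already in the plane (Theorem~\ref{thm:main}). This answers both questions. We also give explicit spectrahedra that have $2^{\Omega(r^2)}$ vertices before any projection is taken (Theorem~\ref{thm:spectrahedra}). These answer a third question from~\cite{FS}, on the algebraic boundary of the polar.

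Our polygons also determine how large $\xc(P)$ can be in terms of $r = \sxc(P)$. It is at most $2^{r^2}$ by~\eqref{eq:fs}, and we show that it can be $2^{\Omega(r^2)}$ (Corollary~\ref{cor:theta}). For comparison, the cyclic polytopes used by Fawzi, Saunderson, and Parrilo~\cite{FSPsparse} to separate the two parameters satisfy $\sxc(P) = O(d \log d)$ and $\xc(P) = \Omega(d^2)$.

In their work on the MaxCut SDP, de Carli Silva and Tun\c{c}el~\cite{CT} study a vertex by writing its normal cone as a linear space minus a face of the semidefinite cone. Dual slack matrices of maximal rank give the interior of the normal cone, where strict complementarity holds. On the boundary of the normal cone it fails generically, which they trace to the curvature of the elliptope around the vertex. We use their description of the normal cone in Section~\ref{sec:spectrahedra}. We produce many vertices whose dual slack matrices, in suitable coordinates, are all close to a multiple of the identity. The off-diagonal entries then provide quadratically many Lagrange multipliers, which may be adjusted freely as long as they stay small. This yields vertices but no straight edges between them, since edges correspond to the boundaries of normal cones. Most of our work consists in reaching those boundaries at the cost of a constant factor in size.

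We present the simpler construction first. Section~\ref{sec:prelim} collects notation, background on factorizations, and a family of quadratic forms that comes from Strassen's work on matrix multiplication. Section~\ref{sec:spectrahedra} uses these forms to build spectrahedra with many vertices. In Section~\ref{sec:polygons} we develop some factorization tools and construct the polygons, and in Section~\ref{sec:linear} we bound the size of their linear lifts.

\section{Preliminaries}
\label{sec:prelim}

Our notation is listed in Table~\ref{tbl:notation}. We often regard a matrix as a function $F(s,t)$ of a row index~$s$ and a column index~$t$, and products of such functions are taken entrywise.

\begin{table}[ht]
\caption{Notation.}
\label{tbl:notation}
\centering
\begin{tabular}{r p{10.5cm}}
\toprule
$[n]$ & the set $\{1,\dots,n\}$ \\
$\ind{\mathcal{A}}$ & $1$ if the statement $\mathcal{A}$ holds, and $0$ otherwise \\
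$e_1,e_2,\dots$ & the standard basis vectors \\
$\Sym{r}$ & the symmetric matrices of order $r$, with $\langle A,B\rangle := \Tr(AB)$ \\
$A \succeq B$ & the matrix $A-B$ is positive semidefinite \\
$\norm{\cdot}$ & the Euclidean norm of a vector, or the operator norm of a matrix \\
$\norm{\cdot}_F$ & the Frobenius norm \\
$\mathcal{N}(\mathcal{S};\bar{x})$ & the normal cone $\{a : \langle a,x\rangle \leq \langle a,\bar{x}\rangle \text{ for all } x \in \mathcal{S}\}$ \\
\bottomrule
\end{tabular}
\end{table}

\subsection{Slack Matrices and PSD Rank}

The \emph{psd rank} of a nonnegative matrix~$F$ is the least~$r$ such that $F(s,t) = \langle A(s),B(t)\rangle$ for some matrices $A(s),B(t) \in \Psd{r}$. A \emph{slack matrix} of a polytope records the slack of each vertex in each facet-defining inequality.

\begin{theorem}[\cite{FMPTW,GPT}]
\label{thm:factorization}
If $P$ is a polytope of positive dimension, then $\sxc(P)$ is the psd rank of any slack matrix of~$P$.
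\end{theorem}

We use the following standard facts freely; see~\cite{FGPRT}. The psd rank is subadditive under sums and under partitions into blocks, and it is submultiplicative under entrywise products. It does not increase when we take submatrices, or when we scale rows and columns by nonnegative numbers. A sum of $r$ nonnegative rank-one matrices has psd rank at most~$r$. So does any matrix of the form $\norm{L(s)U(t)}_F^2$, where $L(s)$ has $r$ columns; this includes the entrywise square of a matrix of rank~$r$.

The next lemma restates the known fact that a Euclidean ball of dimension~$r$ has a semidefinite lift of size $O(\sqrt{r})$; see~\cite[Example~1.5]{Thomas} and~\cite{LiShu}.

\begin{lemma}
\label{lem:ball}
Let $E$ be a matrix of rank at most~$r$ whose entries lie in $[-1/r,1/r]$. Then the matrix $1+E(s,t)$ has psd rank at most $2\lceil\sqrt{r}\,\rceil+2$.
\end{lemma}

\begin{proof}
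Among the rows of~$E$, choose a basis of the row space of maximum volume. By Cramer's rule, every row is a combination of these with coefficients in $[-1,1]$. After rescaling by $r^{\pm1/2}$, we get $E(s,t) = a_s^{\tp}b_t$ with $a_s,b_t \in \Reals^r$ of norm at most~$1$. Hence,
\[
2(1+E(s,t)) = \norm{a_s+b_t}^2 + (1-\norm{a_s}^2) + (1-\norm{b_t}^2).
\]
Arrange $a_s$ and $b_t$, padded with zeros, into square matrices $A_s$ and $B_t$ of order $\lceil\sqrt{r}\,\rceil$. The first term is then $\norm{[A_s \;\; I]\,[I \;\; B_t^{\tp}]^{\tp}}_F^2$, and the other two are nonnegative of rank at most one.
\end{proof}

\subsection{Many Quadratic Forms in One Gram Matrix}

Throughout the paper, $m \geq 3$ is an integer and
\[
n := m^2-1.
\]
List the cells $(x,y)$ of $[m]^2 \setminus \{(m,1)\}$ as $(x_1,y_1),\dots,(x_n,y_n)$ in increasing order of $x-y$, breaking ties by increasing~$x$. For $v \in \Reals^n$ and $k \in [n]$, define
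\begin{equation}
\label{eq:D}
D(v) := \sum_{j=1}^n v_j\,(e_{x_j}+e_{m+y_j})\,e_{x_j+y_j}^{\tp} \in \Reals^{2m \times 2m},
\qquad
q_k(v) := \bigl(D(v)D(v)^{\tp}\bigr)_{x_k,\,m+y_k}.
\end{equation}
This is essentially the arrangement by which Strassen~\cite[Theorem~6.6]{Strassen} degenerates one product of matrices of order~$m$ to $\Omega(m^2)$ independent products of scalars. We need the following form of it.

\begin{lemma}
\label{lem:forms}
For $k \in [n]$, set $J_k := \{j \in [n] : j \geq k+2, \text{ and } x_j = x_k \text{ or } y_j = y_k\}$. There is a set $\mathcal{C}_k$ of at most $n$ pairs $(i,j)$, each with $i < k$ and $j \in J_k$, such that
\[
q_k(v) = v_k^2 + \sum_{(i,j) \in \mathcal{C}_k} v_iv_j.
\]
\end{lemma}

\begin{proof}
Write $(x,y) := (x_k,y_k)$. Then $q_k(v)$ is the sum of the products of the entries of~$v$ at the cells $(x,y+d)$ and $(x+d,y)$, over all integers~$d$ for which both cells are in the list. The term with $d=0$ is~$v_k^2$. If $d \neq 0$, one of the two cells precedes $(x,y)$ and the other one follows it. It remains to find a cell strictly between $(x,y)$ and the later one. If $|d| \geq 2$, take any cell $(x',y')$ with $x'-y' = x-y+1$. If $d=1$, take $(x+1,y+1)$. If $d=-1$ and $y \geq 3$, take $(x-1,y-2)$. If $d=-1$ and $y=2$, then $(x,1)$ is in the list, so $x<m$ and we take $(x+1,3)$.
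\end{proof}

For $c \in \Reals^n$, set
\[
S(c) := \tfrac12 I + \tfrac12\sum_{k=1}^n c_k\bigl(e_{x_k}e_{m+y_k}^{\tp} + e_{m+y_k}e_{x_k}^{\tp}\bigr),
\qquad
Q_c(v) := \norm{v}^2 + \sum_{k=1}^n c_kq_k(v).
\]
Since $\norm{D(v)}_F^2 = 2\norm{v}^2$, we have $Q_c(v) = \langle S(c),D(v)D(v)^{\tp}\rangle$. Moreover, $\norm{2S(c)-I} \leq \norm{c}$. Hence,
\begin{equation}
\label{eq:Q}
\norm{c} \leq 1 \implies S(c) \succeq 0 \quad\text{and}\quad (1-\norm{c})\norm{v}^2 \leq Q_c(v) \leq 2\norm{v}^2.
\end{equation}

\section{Explicit Spectrahedra with Many Vertices}
\label{sec:spectrahedra}

If the entries of~$v$ decrease quickly enough, then $q_k(v)$ is close to~$v_k^2$. Thus a matrix of order $O(m)$ can imitate $n$ constraints of the form $u_k^2=1$, for which the elliptope needs order about~$n$.

\begin{theorem}
\label{thm:spectrahedra}
Set $r_k := n^{-3^k}$ for $k \in [n]$. The compact spectrahedron
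\[
\mathcal{S}_m := \left\{
\begin{bmatrix} I & D(v)^{\tp} \\ D(v) & Z \end{bmatrix} \in \Psd{4m} :
v \in \Reals^n,\ \Tr(Z) = 2r_1^2,\ Z_{x_k,\,m+y_k} = r_k^2 \text{ for } 2 \leq k \leq n
\right\}
\]
has at least $2^{m^2-1}$ vertices.
\end{theorem}

\begin{proof}
Consider the system
\begin{equation}
\label{eq:system}
\norm{v}^2 = r_1^2, \qquad q_k(v) = r_k^2 \quad (2 \leq k \leq n).
\end{equation}
Substitute $v_k = r_ku_k$. By Lemma~\ref{lem:forms}, the $k$th equation becomes $u_k^2 + g_k(u) = 1$, where $g_k$ is a quadratic form with at most $n$ monomials and with coefficients in $[0,n^{-3}]$. Since $n \geq 8$, both $|g_k|$ and $\norm{\nabla g_k}_1$ are at most $1/16$ on $[-2,2]^n$. So, for each $\tau \in \{\pm1\}^n$, the map $u \mapsto (\tau_k\sqrt{1-g_k(u)})_{k \in [n]}$ is a contraction of this cube in the $\infty$-norm. Its fixed point has sign vector~$\tau$, and there the Jacobian of the equations is strictly diagonally dominant. Hence, \eqref{eq:system} has $2^n$ real solutions with nonsingular Jacobian.

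Let $\bar{v}$ be one of them, and let $\bar{X} \in \mathcal{S}_m$ be the point with $v = \bar{v}$ and $Z = D(\bar{v})D(\bar{v})^{\tp}$. The matrix $V := [-D(\bar{v}) \;\; I]$ satisfies $V\bar{X} = 0$. Let $\mathcal{L}$ be the linear space parallel to the affine space that defines~$\mathcal{S}_m$. Just as for the elliptope~\cite{CT}, weak duality gives
\[
\mathcal{N}(\mathcal{S}_m;\bar{X}) \supseteq \mathcal{L}^{\perp} - \{V^{\tp}SV : S \in \Psd{2m}\}.
\]
Suppose that $X'$ is orthogonal to the cone on the right. Then $X' \in \mathcal{L}$, say with blocks $D(v')$ and~$Z'$, and
\[
0 = VX'V^{\tp} = Z' - D(\bar{v})D(v')^{\tp} - D(v')D(\bar{v})^{\tp}.
\]
The linear constraints on~$Z'$ now say that $v'$ lies in the nullspace of the Jacobian of~\eqref{eq:system} at~$\bar{v}$. Thus $v'=0$ and $X'=0$, so $\bar{X}$ is a vertex.
\end{proof}

Regard $\mathcal{S}_m$ as a convex body in its affine hull, with the origin in its interior. Each vertex contributes a linear factor to any nonzero polynomial that vanishes on the boundary of the polar; see the proof of~\cite[Theorem~4]{FS}. Any such polynomial therefore has degree at least $2^{m^2-1}$. This provides the explicit example requested in~\cite[Section~5]{FS}.

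\section{Polygons with Many Vertices and Small Lifts}
\label{sec:polygons}

We begin with an informal outline. The vertices of our polygon are attached to the nodes of a binary tree with $n$ levels, and each level works at a much smaller scale than the previous one. Every edge is also assigned a level. For an edge~$s$ and a vertex~$t$, we write the slack as $F(s,t) = K(s,t) + R(s,t)$. The matrix~$K$ comes from dual certificates like those in Section~\ref{sec:spectrahedra}, and it accounts for the positions of $s$ and~$t$ in the tree. The remainder~$R$ has rank $O(n)$. It is nearly a function of~$s$ when $t$ is much deeper than~$s$, and nearly a function of~$t$ when $s$ is deeper than~$t$. This brings it within reach of Lemma~\ref{lem:ball}.

Call a nonnegative matrix \emph{light} if its psd rank is at most an absolute constant times~$m$. The constant may grow from one statement to the next, but each statement will be applied an absolutely bounded number of times.

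\subsection{Factorizations of Labeled Matrices}
\label{sec:labeled}

In this subsection, each row~$s$ has a label $k = k(s) \in [n]$, and each column~$t$ has a label $h = h(t) \in \{0,\dots,n\}$. Fix distinct positive reals $\theta_0,\dots,\theta_n$, and define the matrices
\begin{equation}
\label{eq:alpha}
\chi := \theta_h/\theta_k, \qquad \alpha := (1-\chi)^2, \qquad \alpha' := (1-1/\chi)^2.
\end{equation}
Each has psd rank at most~$2$. The last two vanish precisely where $h=k$.

Call a matrix \emph{layered} if it is a sum of an absolutely bounded number of terms of the form $g(s,h)\beta(t)$ or $\gamma(s)f(k,t)$, for arbitrary real functions $g,\beta,\gamma,f$. Each such term has rank at most $n+1 = m^2$. A layered matrix remains layered when it is multiplied by a function of~$s$, by a function of~$t$, or by a function of $(k,h)$.

\begin{lemma}
\label{lem:layered}
Let $R$ be layered, let $G(s)$ and $G'(t)$ be positive, and set $E := R - \alpha G - \alpha'G'$. Suppose that
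\[
R = 0 \text{ if } h=k, \qquad
|E| \leq 2^{1-m}\alpha G \text{ if } h>k, \qquad
|E| \leq 2^{1-m}\alpha'G' \text{ if } h<k.
\]
If $m$ exceeds an absolute constant, then $R$ is light.
\end{lemma}

\begin{proof}
Let $E_+$ be equal to $E/(\alpha G)$ where $h>k$, and zero elsewhere. Let $E_-$ be equal to $E/(\alpha'G')$ where $h<k$, and zero elsewhere. Both matrices are layered, so their ranks are at most $Cm^2$ for an absolute constant~$C$. For large~$m$ we have $2^{1-m} \leq 1/(Cm^2)$, so $1+E_+$ and $1+E_-$ are light by Lemma~\ref{lem:ball}. Finally, $R = \alpha G(1+E_+) + \alpha'G'(1+E_-)$.
\end{proof}

The cross terms of the forms~$q_k$ will produce errors that need not be layered. The next lemma absorbs them.

\begin{lemma}
\label{lem:lines}
There is a function $\Gamma(k,h)$, which depends only on~$m$ and vanishes for $h=k$, with the following property. Let
\[
E(s,t) = \sum_{j \in J_k} \gamma_j(s)\beta_j(t),
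\]
where $|\gamma_j| \leq 1$, $|\beta_j| \leq 1$, and $\beta_j(t) = 0$ whenever $j \geq h+2$. Then $E+\Gamma$ is light.
\end{lemma}

\begin{proof}
We treat the part of the sum in which $y_j = y_k$. The part in which $x_j = x_k$ is symmetric, and the two resulting functions~$\Gamma$ are added.

Set $y_0 := 1$ and $I_p := \{x_j : j \in [n],\ j \geq p+2,\ y_j = y_p\}$ for $0 \leq p \leq n$. Write $\beta(x_j,y_j,t) := \beta_j(t)$ and $\beta(m,1,t) := 0$. Then we may write
\[
E(s,t) = \sum_{x \in [m]} \gamma(x,s)\,\beta(x,y_k,t),
\qquad\text{where}\quad
|\gamma(x,s)| \leq \ind{x \in I_k}
\quad\text{and}\quad
|\beta(x,y_h,t)| \leq \ind{x \notin I_h}.
\]
Define $E'$ by the same sum with $y_h$ in place of~$y_k$. Apply the identity
\[
2(ab+\gamma\beta) = (a+\gamma)(b+\beta) + (a-\gamma)(b-\beta)
\]
to each of its terms, with $a = \ind{x \in I_k}$ and $b = \ind{x \notin I_h}$. This shows that $E' + |I_k \setminus I_h|$ is a sum of $2m$ nonnegative matrices of rank at most one.

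Next, $E-E' = (y_k-y_h)^2E''$, where
\[
E''(s,t) := \sum_{x,y \in [m]} \ind{y=y_k}\,\gamma(x,s) \cdot \frac{\beta(x,y,t)-\beta(x,y_h,t)}{(y-y_h)^2}
\]
and the fraction is taken to be zero if $y=y_h$. This matrix has rank at most~$m^2$ and entries in $[-2m,2m]$, so $2m^3+E''$ is light by Lemma~\ref{lem:ball}. Since $(y_k-y_h)^2$ has psd rank at most~$2$, we may take $\Gamma := |I_k \setminus I_h| + 2m^3(y_k-y_h)^2$.
\end{proof}

Our last tool lets us use one certificate where $h=k$, and almost exactly another one where $\chi$ is small. Note that $\alpha$ may be much larger than~$1$.

\begin{lemma}
\label{lem:interpolation}
Let $A_0(s),A_1(s),B(t) \in \Psd{10m}$, and suppose that $\norm{A_0(s)-A_1(s)} \leq \eta(s)$. Then the matrix $\langle (1-\alpha)A_0 + \alpha A_1 + \alpha\chi^2\eta I,\,B\rangle$ is light.
\end{lemma}

\begin{proof}
Set $Z := A_1^{1/2}-A_0^{1/2}$. We have $A_1 \preceq (A_0^{1/2}+\sqrt{\eta}\,I)^2$, and likewise with the indices exchanged. Since the square root is operator monotone, $Z^2 \preceq \eta I$. Using $1-\alpha = 2\chi-\chi^2$, we get
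\[
(1-\alpha)A_0 + \alpha A_1 + \alpha\chi^2\eta I
= (A_0^{1/2}+\alpha Z)^2 + 2\alpha\chi Z^2 + \alpha\chi^2(\eta I-Z^2).
\]
The last two terms give light matrices when paired with~$B$. For the first one, write $A_0^{1/2}+\alpha Z = \sum_{d=0}^2 \theta_h^d Z_d(s)$. Pairing its square with~$B$ gives $\norm{\sum_{d=0}^2 Z_d(s)\,\theta_h^dB(t)^{1/2}}_F^2$, which has psd rank at most $30m$.
\end{proof}

\subsection{The Points and Their Dual Certificates}
\label{sec:points}

For the rest of Section~\ref{sec:polygons}, the integer~$m$ is fixed, $M := 2^m$, and $\omega \in [2M,3M]$ is arbitrary. The parameter~$\omega$ matters only in Section~\ref{sec:linear}. Let $T$ be a large real number, and set
\[
\eps_j := \exp(-T^j) \quad (j \in \Reals), \qquad W_j := \eps_j^3, \qquad \Lambda := \Diag(W_1,\dots,W_n)^{1/2}.
\]
The symbols $O(\cdot)$ and $o(\cdot)$ now refer to $T \to \infty$, with implied bounds that depend only on~$m$. All statements are meant for $T$ larger than a threshold that depends only on~$m$. We shall constantly use that
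\begin{equation}
\label{eq:scales}
i<j \implies \eps_i = \eps_j^{o(1)};
\end{equation}
in particular, every fixed positive power of~$\eps_j$ is then negligible compared with every fixed power of~$\eps_i$.

For $k \in [n-1]$ and $u \in \Reals^n$, define $f_k(u) := q_k(\Lambda^2u) - W_k^2(1+\eps_{k+1}^2u_{k+1})$. Coupling each coordinate weakly to the next one is the device by which deformed cubes keep all their vertices in a planar shadow; see~\cite{AZ}. By Lemma~\ref{lem:forms},
\begin{equation}
\label{eq:f}
\frac{f_k(u)}{W_k^2} = u_k^2 - 1 - \eps_{k+1}^2u_{k+1} + g_k(u),
\qquad
g_k(u) := \sum_{(i,j) \in \mathcal{C}_k} \frac{W_iW_j}{W_k^2}\,u_iu_j.
\end{equation}
In each term of~$g_k$ we have $i<k$ and $j \geq k+2$, and the coefficient is $o(\eps_j^2)$.

Set $\Xi := \{0,\pm2,\pm4,\pm8,\dots,\pm M\}$. A \emph{point} of \emph{level} $\ell \in [n]$ is a pair $t = (\tau,\xi) \in \{\pm1\}^{\ell-1} \times \Xi$. We write $\ell(t)$ and $\xi(t)$ when needed; plain $\ell$ and~$\xi$ always refer to the point called~$t$. The number of points is $(2^n-1)(2m+1) \geq 2^{m^2}$.

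\begin{lemma}
\label{lem:points}
For each point $t = (\tau,\xi)$ there is a vector $u = u(t) \in \Reals^n$ such that
\[
f_j(u) = 0 \text{ and } u_j = \tau_j+o(1) \text{ for } j<\ell, \qquad u_\ell = \xi, \qquad u_j = 0 \text{ for } j>\ell.
\]
If $t$ and $t'$ have levels at least~$k$ and the same first $k-1$ signs, then $u_j(t)-u_j(t') = O(\eps_k^2)$ for all $j<k$.
\end{lemma}

\begin{proof}
On $[-M,M]^n$, set $\Phi_j(u) := \tau_j(1+\eps_{j+1}^2u_{j+1}-g_j(u))^{1/2}$ for $j<\ell$. Then $\Phi_j = \tau_j+o(1)$, and all partial derivatives of~$\Phi_j$ are $o(1)$. So, once $u_\ell,\dots,u_n$ are fixed, the equations $u_j = \Phi_j(u)$ have a unique solution by the contraction principle. For the last claim, note that $\partial\Phi_j/\partial u_i = O(\eps_k^2)$ whenever $j<k \leq i$. Hence, the largest of the differences in question, say~$\delta$, satisfies $\delta \leq o(1)\delta + O(\eps_k^2)$.
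\end{proof}

The vectors $u(t)$ are distinct, since $\pm1 \notin \Xi$. We place the point~$t$ in the plane at
\begin{equation}
\label{eq:XY}
X(t) := u_1(t), \qquad
Y(t) := \norm{\Lambda u(t)}^2 + \norm{\Lambda^2u(t)}^2 + \tfrac12W_\ell - \eps_{n+1}\zeta(t),
\end{equation}
where $\zeta(t) := \sqrt{\omega+X(t)}$. The next result describes a pencil of lines through each point by means of Lagrange multipliers for the equations $f_j=0$.

\begin{proposition}
\label{prop:certificate}
Let $v$ be a point, let $k \in [n]$, and let $\nu \in [-M,M]$. There exist $\lambda \in \Reals$ and $c \in \Reals^n$, both affine in~$\nu$, such that $\norm{c} = o(1)$ and, for every point~$t$,
\begin{equation}
\label{eq:certificate}
Y(t)-Y(v)-\lambda\bigl(X(t)-X(v)\bigr)
= H(t) + \norm{\Lambda\Delta}^2 - \nu W_k\Delta_k + \tfrac12(W_\ell-W_{\ell(v)}) + \psi(t),
\end{equation}
where
\[
\Delta := u(t)-u(v), \qquad
H(t) := Q_c(\Lambda^2\Delta) + \eps_{n+1}\frac{(\zeta(t)-\zeta(v))^2}{2\zeta(v)},
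\]
and the following properties hold.
\begin{enumerate}
\item[(i)] The term $\psi(t)$ depends on~$t$ only through $\ell$ and~$\xi$, and it is affine in~$\xi^2$ for each~$\ell$. It is $O(\eps_{p+1})$ for $p := \min\{\ell,\ell(v)\}$. If $\ell = \ell(v)$, then $\psi(t) = O(\eps_{\ell+1})\,(\xi^2-\xi(v)^2)$.
\item[(ii)] Suppose that $v$ and $v'$ have levels at least~$k$ and the same first $k-1$ signs. Then the vector~$c'$ obtained from $v'$, $k$, and any $\nu' \in [-M,M]$ satisfies $\norm{c-c'} = O(\eps_k^{1/2})$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $c_n := 0$, and consider the Lagrangian
\[
\varphi(u) := \norm{\Lambda u}^2 + \norm{\Lambda^2u}^2 + \sum_{j<n} c_jf_j(u).
\]
Its quadratic part is $\norm{\Lambda u}^2 + Q_c(\Lambda^2u)$. We require that $\partial_i\varphi(u(v)) = -\nu W_k\ind{i=k}$ for $2 \leq i \leq n$. Explicitly, these equations are
\begin{equation}
\label{eq:multipliers}
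c_{i-1} = \frac{\eps_i}{W_{i-1}^2}\Bigl(2(1+W_i)u_i(v) + \nu\ind{i=k} + \sum_{j<n} c_j\,(\partial_iq_j)(\Lambda^2u(v))\Bigr).
\end{equation}
The factor in front is $\eps_i^{1-o(1)}$, and the data inside the parentheses are $O(1)$. So this linear system has a unique solution, which is affine in~$\nu$ and satisfies $\norm{c} = o(1)$ and $W_j^2c_j = O(\eps_{j+1})$.

We now have $\nabla\varphi(u(v)) = \lambda'e_1 - \nu W_ke_k$ for some~$\lambda'$ that is affine in~$\nu$. Expand $\varphi$ around $u(v)$, and use
\[
\zeta(v)-\zeta(t) = \frac{(\zeta(t)-\zeta(v))^2-\Delta_1}{2\zeta(v)}.
\]
This gives~\eqref{eq:certificate} with
\[
\lambda := \lambda' - \frac{\eps_{n+1}}{2\zeta(v)}, \qquad
\psi(t) := \sum_{j<n} c_j\bigl(f_j(u(v))-f_j(u(t))\bigr).
\]
By~\eqref{eq:f} and Lemma~\ref{lem:points}, $f_j(u(t)) = W_j^2(\ind{j=\ell}\,\xi^2-\ind{j \geq \ell})$. This proves~(i).

For~(ii), the entries $c_{i-1}$ and $c'_{i-1}$ with $i \geq k$ are $O(\eps_k^{1/2})$. The equations~\eqref{eq:multipliers} with $i<k$ do not involve~$\nu$. They involve $v$ only through $u_i(v)$ and $\Lambda^2u(v)$, which change by $O(\eps_k^2)$ when $v$ is replaced by~$v'$, by Lemma~\ref{lem:points}. Hence, $\norm{c-c'} \leq O(\eps_k^{1/2}) + o(1)\norm{c-c'}$.
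\end{proof}

\subsection{The Edges}
\label{sec:edges}

We next list the pairs of points that will be the edges. For $k \in [n]$ and $\sigma \in \{\pm1\}^{k-1}$, the following pairs are \emph{links} of level~$k$:
\begin{itemize}
\item the \emph{plain links} $\{(\sigma,a),(\sigma,b)\}$, where $a$ and $b$ are consecutive elements of~$\Xi$, except that the pairs with $ab=0$ are omitted if $k<n$;
\item if $k<n$, the \emph{bridges} $\{(\sigma,(1+\kappa)\pi),\,(\sigma\pi,\kappa M)\}$, where $\pi,\kappa \in \{\pm1\}$ and $\sigma\pi$ denotes $\sigma$ with $\pi$ appended.
\end{itemize}
By downward induction on~$k$, the links among the points whose sign vectors begin with~$\sigma$ form a path through all these points, from $(\sigma,-M)$ to $(\sigma,M)$. Indeed, the path for $\sigma\pi$ and two bridges take the place of the omitted pair $\{(\sigma,0),(\sigma,2\pi)\}$. In particular, the links form a path through all the points.

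\begin{lemma}
\label{lem:slope}
Let $v$ and $v'$ be the ends of a link of level~$k$, in either order, and let $d$ be the limit of $u_k(v')-u_k(v)$. Then $X(v) \neq X(v')$, and \eqref{eq:certificate} vanishes at $t=v'$ for a value $\nu \in [-M,M]$ that satisfies
\[
\nu = d + \frac{\ind{\ell(v')=k}-\ind{\ell(v)=k}}{2d} + o(1).
\]
\end{lemma}

\begin{proof}
Take $t=v'$. By Lemma~\ref{lem:points}, $\Delta_j^2 = O(\eps_k^4) = o(W_k)$ for $j<k$. So $H(v') = o(W_k)$ by~\eqref{eq:Q}, and $\norm{\Lambda\Delta}^2 = W_k(d^2+o(1))$. Also, $\psi(v') = o(W_k)$. Hence, the right side of~\eqref{eq:certificate} is
\[
W_k\bigl(d^2-\nu d+\tfrac12(\ind{\ell(v')=k}-\ind{\ell(v)=k})+o(1)\bigr),
\]
uniformly in $\nu \in [-M,M]$. Since $1 \leq |d| \leq M/2$, this affine function of~$\nu$ has a root as claimed. It is not constant, so the left side of~\eqref{eq:certificate} shows that $X(v) \neq X(v')$.
\end{proof}

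For a link~$s$ and a point~$t$, let $F(s,t)$ be the signed vertical distance from the line through the ends of~$s$ up to $(X(t),Y(t))$. Let $k$ be the level of~$s$, and let $v$ be either of its ends. With $\nu$ as in Lemma~\ref{lem:slope}, both sides of~\eqref{eq:certificate} are equal to $F(s,t)$.

We split off a semidefinite part of~$F$, in which we modify the center and the weight of the $k$th coordinate. Given $\rho \in [-1,1]$ and $z \in \Reals$, let $\Delta'$ be obtained from~$\Delta$ by replacing its $k$th entry with $u_k(t)-z$. Set
\[
K(s,t) := H(t) + Q_{\rho e_k}(\Lambda\Delta'), \qquad R(s,t) := F(s,t)-K(s,t).
\]
Since $u_j(v) = 0$ for $j \geq k+2$, Lemma~\ref{lem:forms} and~\eqref{eq:certificate} give
\begin{equation}
\label{eq:R}
\begin{split}
R(s,t) = {}& W_k\Bigl[\Delta_k^2-\nu\Delta_k-(1+\rho)(u_k(t)-z)^2\Bigr] + \tfrac12(W_\ell-W_{\ell(v)}) + \psi(t) \\
& - \rho\sum_{(i,j) \in \mathcal{C}_k} \sqrt{W_iW_j}\,\bigl(u_i(t)-u_i(v)\bigr)u_j(t).
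\end{split}
\end{equation}
The last sum is $O(\eps_{k+2})$, and it vanishes if $\ell \leq k+1$.

Color the elements of~$\Xi$ alternately with two colors, in increasing order, and give each point $(\tau,\xi)$ the color of~$\xi$. Fix one of the colors. We make two choices of $(v,\rho,z)$ for each link~$s$.
\begin{itemize}
\item For the splitting $F = K_1+R_1$: if $s$ is plain, let $v$ be either end and set $\rho := 1$. If $s$ is a bridge, let $v$ be its end $(\sigma\pi,\kappa M)$ and set $\rho := \nu/(2u_k(v))$. In the latter case, Lemma~\ref{lem:slope} gives $\nu = \frac32\kappa\pi+o(1)$, so $\rho = \frac34\kappa+o(1)$. In both cases, set
\[
z := \frac{2u_k(v)+\nu}{2(1+\rho)}.
\]
\item For the splitting $F = K_0+R_0$: if $s$ is plain, let $v$ be its end of the fixed color. If $s$ is a bridge, let $v$ be its end of level~$k$. Keep the number~$\rho$ from the previous item, and let $z := \xi(t)$ vary with~$t$.
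\end{itemize}

\begin{lemma}
\label{lem:K}
There are matrices $A_0(s),A_1(s),B(t) \in \Psd{10m}$ such that $K_i(s,t) = \langle A_i(s),B(t)\rangle$ for $i \in \{0,1\}$, $\Tr B(t) = O(1)$, and $\norm{A_0(s)-A_1(s)} \leq \eps_k^{1/3}$ for each link~$s$ of level~$k$.
\end{lemma}

\begin{proof}
Let $U(t)$ be obtained by stacking the five $2m \times 2m$ matrices $D(\Lambda^2u(t))$, $D(\Lambda u(t))$, $I$, $\xi(t)I$, and $\zeta(t)I$. Set $B(t) := U(t)U(t)^{\tp}$. Fix $i$, with the corresponding $v$, $c$, and~$\rho$. Let $u^\circ$ be obtained from $u(v)$ by replacing its $k$th entry with $0$ if $i=0$, and with $z$ if $i=1$. Define the block rows
\begin{align*}
L_1 &:= [\,I \quad 0 \quad {-D(\Lambda^2u(v))} \quad 0 \quad 0\,], \\
L_2 &:= [\,0 \quad I \quad {-D(\Lambda u^\circ)} \quad {-\ind{i=0}D(\Lambda e_k)} \quad 0\,], \\
L_3 &:= [\,0 \quad 0 \quad {-\zeta(v)I} \quad 0 \quad I\,].
\end{align*}
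Their products with $U(t)$ are $D(\Lambda^2\Delta)$, $D(\Lambda\Delta')$, and $(\zeta(t)-\zeta(v))I$. So we may take
\[
A_i(s) := L_1^{\tp}S(c)L_1 + L_2^{\tp}S(\rho e_k)L_2 + \frac{\eps_{n+1}}{4m\zeta(v)}L_3^{\tp}L_3,
\]
which is positive semidefinite by~\eqref{eq:Q}. All these matrices are $O(1)$, and the third term is $O(\eps_{n+1})$. When $i$ changes, $\rho$ stays the same, $L_1$ and $L_2$ change by $O(\eps_k^{3/2})$ by Lemma~\ref{lem:points}, and $c$ changes by $O(\eps_k^{1/2})$ by Proposition~\ref{prop:certificate}(ii). Hence, $\norm{A_0(s)-A_1(s)} = O(\eps_k^{1/2})$.
\end{proof}

\begin{proposition}
\label{prop:remainders}
For each link~$s$ of level~$k$ there is a number $G(s)$, with $W_{k+1} \leq G(s) = O(W_k)$, such that the following hold for each point~$t$.
\begin{enumerate}
\item[(i)] If $\ell<k$, then $R_1(s,t) = (\frac12+o(1))W_\ell$.
\item[(ii)] If $\ell=k$, then $R_0(s,t)$ is a polynomial in~$\xi$ of degree at most two whose coefficients do not depend on~$t$. Its value is $O(W_k)$, and it is nonnegative if $t$ has the fixed color.
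\item[(iii)] If $\ell=k+1$, then $R_1(s,t)$ is a polynomial of the same kind. Its value is $O(W_k)$ and nonnegative.
\item[(iv)] If $\ell \geq k+2$, then $|R_1(s,t)/G(s)-1| \leq 1/M+o(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\ell<k$, then every term of~\eqref{eq:R} other than $\frac12W_\ell$ is $O(\eps_{\ell+1})$. This proves~(i).

For~(ii), set $a := \xi(v)$. We have $u_k(t) = z = \xi$ and $\ell(v) = k$, so
\[
R_0(s,t) = W_k(\xi-a)(\xi-a-\nu) + \psi(t) = W_k(\xi-a)\bigl(\xi-a-\nu+o(1)\bigr).
\]
Let $a'$ be the limit of $a+\nu$. By Lemma~\ref{lem:slope}, if $s$ is plain, then $a'$ is a neighbor of~$a$ in~$\Xi$, so it does not have the fixed color. If $s$ is a bridge, then $a = (1+\kappa)\pi$ and $a' = a-\kappa\pi/2$. In either case, the closed interval between $a$ and~$a'$ contains no element of $\Xi \setminus \{a\}$ of the fixed color. This proves~(ii).

If $k=n$, then (iii) and~(iv) are vacuous, and we set $G(s) := W_n$. So let $k<n$ and $\ell \geq k+1$. The choice of~$z$ for~$R_1$ makes the bracket in~\eqref{eq:R} equal to
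\begin{equation}
\label{eq:bracket}
-\rho\,u_k(t)^2 + u_k(v)^2 + \nu u_k(v) - (1+\rho)z^2.
\end{equation}
Moreover, $f_k(u(t)) = 0$ means that
\begin{equation}
\label{eq:square}
u_k(t)^2 = 1 + \eps_{k+1}^2u_{k+1}(t) - g_k(u(t)),
\end{equation}
where $g_k(u(t))$ is $O(\eps_{k+2})$ and vanishes if $\ell=k+1$. Thus $R_1(s,t)$ is a polynomial as claimed in~(iii).

Suppose that $s = \{(\sigma,a),(\sigma,b)\}$ is plain. Then one of $a$ and~$b$ is twice the other, and $ab \geq 8$. The expression~\eqref{eq:bracket} tends to $-1+ab-(a+b)^2/8 = 7ab/16-1$. Since $\ell(v)=k$, we get
\[
R_1(s,t) = (1+o(1))G(s), \qquad\text{where } G(s) := \bigl(\tfrac{7}{16}ab-\tfrac32\bigr)W_k \geq 2W_k.
\]
This proves (iii) and~(iv) for plain links.

Suppose now that $s$ is a bridge. Then $z = u_k(v)$, and \eqref{eq:bracket} equals $\rho(u_k(v)^2-u_k(t)^2)$. Apply~\eqref{eq:square} to both $v$ and~$t$. Since $\ell(v) = k+1$ and $\xi(v) = \kappa M$, we find that
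\[
R_1(s,t) = \rho W_k\eps_{k+1}^2\bigl(\kappa M-u_{k+1}(t)\bigr) + O(W_{k+1})
= \tfrac34W_k\eps_{k+1}^2\bigl(M-\kappa u_{k+1}(t)+o(1)\bigr).
\]
Set $G(s) := \frac34MW_k\eps_{k+1}^2$. If $\ell \geq k+2$, then $u_{k+1}(t) = \pm1+o(1)$, which gives~(iv). If $\ell=k+1$, then $R_1(s,t)>0$ unless $\xi = \kappa M$. In that case every term of~\eqref{eq:R} is exactly zero.
\end{proof}

\begin{corollary}
\label{cor:convex}
If the point~$t$ is not an end of the link~$s$, then $F(s,t)>0$. The coordinate~$X$ is strictly monotone along the path of links.
\end{corollary}

\begin{proof}
If $\ell \neq k$, use $F = K_1+R_1$. If $\ell=k$, use $F = K_0+R_0$ for the color of~$t$. The remainder is nonnegative by Proposition~\ref{prop:remainders}, so $F(s,t) \geq Q_c(\Lambda^2\Delta) > 0$ by~\eqref{eq:Q}. If two consecutive links left their common end on the same side, each would lie strictly above the other near that end, which is absurd.
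\end{proof}

\subsection{Factorization of the Slack Matrix}

\begin{proposition}
\label{prop:light}
If $m$ exceeds an absolute constant, then $F$ is light.
\end{proposition}

\begin{proof}
Partition the rows by the parity of the level~$k$, and the columns by their color and by the parity of the level~$\ell$. It suffices to treat one of the eight resulting blocks; its color is the one that we fix in the definition of $K_0$ and~$R_0$. Let $\delta \in \{0,1\}$ be the parity of $\ell-k$ in this block. Label each row by its level~$k$ and each column by $h := \ell-\delta$. Then $h \equiv k \pmod 2$, so
\[
h>k \implies \ell \geq h \geq k+2, \qquad h<k \implies \ell<k.
\]
Use~\eqref{eq:alpha} with $\theta_j := \eps_{j-1/2}$. Take $G(s)$ from Proposition~\ref{prop:remainders}, and set $G'(t) := W_\ell/2$ and $\eta(s) := \eps_k^{1/3}$. From~\eqref{eq:scales} we obtain
\begin{alignat}{2}
\label{eq:below}
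h>k &\implies{} & &\chi \leq \eps_{k+3/2}/\theta_k = o(G), \quad \alpha = 1+o(1), \quad \alpha'G' \leq W_h/\theta_h^2 = o(G), \\
\label{eq:above}
h<k &\implies{} & &\chi \leq 1/\theta_k = \eps_k^{-o(1)}, \quad \alpha' = 1+o(1), \quad \alpha G = O(\chi^2W_k) = o(G').
\end{alignat}

\emph{The semidefinite part.} If $\delta=1$, set $\bar{K} := K_1$. If $\delta=0$, set
\[
\bar{K} := (1-\alpha)K_0 + \alpha K_1 + \alpha\chi^2\eta\Tr B.
\]
Then $\bar{K}$ is light by Lemmas~\ref{lem:K} and~\ref{lem:interpolation}. Set $\bar{R} := F-\bar{K}$. If $\delta=1$, then $\bar{R} = R_1$. If $\delta=0$, then
\[
\bar{R}-R_1 = (1-\alpha)(K_1-K_0) - \alpha\chi^2\eta\Tr B,
\]
and $K_1-K_0 = O(\eta)$. This difference is $O(\chi) = o(G)$ if $h>k$, and it is $O(\chi^4\eta) = o(G')$ if $h<k$. In both cases, Proposition~\ref{prop:remainders} yields
\begin{equation}
\label{eq:Rbar}
|\bar{R}/G-1| \leq 1/M+o(1) \text{ if } h>k, \qquad \bar{R}/G' = 1+o(1) \text{ if } h<k.
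\end{equation}

\emph{The entries with equal labels.} If $h=k$, then $\alpha=0$ and $\ell = k+\delta$, so $\bar{R} = R_\delta$. By Proposition~\ref{prop:remainders}, there we have $\bar{R}(s,t) = p_s(\xi)$, for a polynomial~$p_s$ of degree at most two that is nonnegative and $O(W_k)$ on the elements of~$\Xi$ of the fixed color. (If $k+\delta>n$, take $p_s := 0$.) Define
\[
P(s,t) := \chi\,p_s(\xi(t))
\]
on the whole block. This matrix is layered. It is also light, being a sum of at most $|\Xi| = 2m+1$ nonnegative matrices of rank at most one.

\emph{The cross terms.} The bracket in~\eqref{eq:R} is a polynomial of degree at most two in $u_k(t)$ and $\xi(t)$, with coefficients that depend on~$s$. Together with Proposition~\ref{prop:certificate}(i), this shows that each of $R_0$ and~$R_1$ is a layered matrix plus
\[
\rho\sum_{(i,j) \in \mathcal{C}_k} \sqrt{W_iW_j}\,u_i(v)u_j(t),
\]
with the corresponding end~$v$. Call these two matrices $E_0$ and~$E_1$. Set $\bar{E} := E_1$ if $\delta=1$, and $\bar{E} := (1-\alpha)E_0+\alpha E_1$ if $\delta=0$. Then $\bar{R}-\bar{E}$ is layered. Expanding $\alpha$ in powers of $\theta_h/\theta_k$ gives
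\[
\bar{E}(s,t) = \eps_{k+2}\sum_{d=0}^2\sum_{j \in J_k} \gamma_{d,j}(s)\,\frac{\theta_h^d\,u_j(t)}{M},
\qquad\text{where } \gamma_{d,j}(s) = O(\eps_{k+2}^{1/2}\theta_k^{-2}) = o(1).
\]
Since $\ell \leq h+1$, we have $u_j(t) = 0$ for $j \geq h+2$. Three applications of Lemma~\ref{lem:lines} show that $E^* := \bar{E}+3\eps_{k+2}\Gamma$ is light. Note that $E^* = O(\eps_{k+2})$, and that $E^*=0$ where $h=k$.

\emph{The rest.} The matrix $R^* := \bar{R}-P-E^*$ is layered, and it vanishes where $h=k$. If $h>k$, then $P+E^* = O(\chi+\eps_{k+2}) = o(G)$. If $h<k$, then $P+E^* = O(\chi W_k) = o(G')$. So \eqref{eq:Rbar} also holds for~$R^*$. By \eqref{eq:below} and~\eqref{eq:above}, the hypotheses of Lemma~\ref{lem:layered} are satisfied, because $2^{1-m} = 2/M$. Hence, $R^*$ is light, and so is $F = \bar{K}+P+E^*+R^*$.
\end{proof}

We can now prove our main result.

\begin{theorem}
\label{thm:main}
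There is an absolute constant~$C$ such that, for every integer $N \geq 3$, some convex $N$-gon~$P_N$ satisfies
\[
\sxc(P_N) \leq C\sqrt{\log N}.
\]
\end{theorem}

\begin{proof}
Let $m$ be the least integer that is large enough for Proposition~\ref{prop:light} and satisfies $2^{m^2} \geq N$. Fix a sufficiently large~$T$, and then any $\omega \in [2M,3M]$. Let $P_N$ be the convex hull of the first $N$ points of the path of links, placed in the plane by~\eqref{eq:XY}. By Corollary~\ref{cor:convex}, these points are distinct vertices of~$P_N$, and the $N-1$ links between them are edges. So a slack matrix of~$P_N$ consists of a submatrix of~$F$ and one more row. The result follows from Proposition~\ref{prop:light} and Theorem~\ref{thm:factorization}.
\end{proof}

\section{Linear Lifts of the Same Polygons}
\label{sec:linear}

By~\eqref{eq:goemans}, the linear lifts of~$P_N$ are at least quadratically larger than its smallest semidefinite lift. We now use the parameter~$\omega$ to make them much larger. Fiorini, Rothvo\ss, and Tiwary~\cite{FRT} proved that $\xc(P) \geq \sqrt{2N}$ for $N$-gons with algebraically independent coordinates. Our coordinates are far from independent, so we measure the dimension of a span of products instead, following the method of Shoup and Smolensky~\cite{SS} for linear circuits.

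\begin{lemma}
\label{lem:products}
Let $Y_1,\dots,Y_N$ be the second coordinates of the vertices of a convex $N$-gon~$P$. Suppose that the $2^N$ products $\prod_{t \in J} Y_t$, for $J \subseteq [N]$, are linearly independent over~$\mathbb{Q}$. Then $\xc(P) \geq \sqrt{N/(3\log N)}$.
\end{lemma}

\begin{proof}
Set $r := \xc(P) \leq N$. After an affine change of coordinates in the lift, $P$ is the projection onto the first two coordinates of a polytope $\{z \in \Reals^d : Az \leq b\}$ with $r$ inequalities and $d<r$. Each vertex of~$P$ is the image of a vertex of this polytope. By Cramer's rule, $Y_t = a_t/a'_t$, where $a_t$ and $a'_t \neq 0$ are values of integer polynomials of degree at most~$r$ in the entries of $A$ and~$b$. There are at most $r^2$ such entries. After multiplication by $a'_1 \cdots a'_N$, each of the $2^N$ products becomes the value of an integer polynomial of degree at most $rN$ in these entries. Hence, $2^N \leq (rN+1)^{r^2} \leq N^{3r^2}$.
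\end{proof}

\begin{theorem}
\label{thm:linear}
The polygons in Theorem~\ref{thm:main} can be chosen so that $\xc(P_N) \geq \sqrt{N/(3\log N)}$.
\end{theorem}

\begin{proof}
Fix $m$ and~$T$ as in the proof of Theorem~\ref{thm:main}. Let $\mathbb{K}$ be the field generated by $\eps_{n+1}$ and by the numbers $X(t)$ and $Y(t)+\eps_{n+1}\zeta(t)$, none of which depends on~$\omega$. Choose $\omega \in [2M,3M]$ transcendental over~$\mathbb{K}$. The numbers $X(t)$ are distinct by Corollary~\ref{cor:convex}, so the elements $\omega+X(t)$ are distinct monic primes of $\mathbb{K}[\omega]$. Thus no product of a nonempty set of them is a square in $\mathbb{K}(\omega)$. It follows that the square roots $\zeta(t)$, for the $N$ vertices of~$P_N$, generate an extension of $\mathbb{K}(\omega)$ of degree~$2^N$. The numbers $Y(t)$ generate the same extension, and each of them has degree two. Hence, their $2^N$ squarefree products span it, and so they are linearly independent. Now apply Lemma~\ref{lem:products}.
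\end{proof}

\begin{corollary}
\label{cor:theta}
Among all polytopes~$P$ with $\sxc(P) \leq r$, the largest number of vertices and the largest value of $\xc(P)$ are both $2^{\Theta(r^2)}$ as $r \to \infty$. The same is true among polygons.
\end{corollary}

\begin{proof}
A polytope with $N$ vertices is an affine image of a simplex with $N$ facets, so both quantities are at most $2^{r^2}$ by~\eqref{eq:fs}. For the lower bounds, take $N := \lfloor 2^{(r/C)^2}\rfloor$ in Theorems~\ref{thm:main} and~\ref{thm:linear}.
\end{proof}

\section{Conclusion}

We have shown that the number of vertices of a polytope forces a semidefinite lift of size $\Omega(\sqrt{\log N})$ and no more. The reason is easiest to see on the dual side. A linear program with $r$ inequalities has $r$ dual slacks, whereas a dual slack matrix of order~$r$ has about $r^2/2$ entries. If this matrix is kept well inside a large face of the semidefinite cone, as strict complementarity allows, then a constant fraction of its entries can serve as independent multipliers. In our construction, each of them supports one binary choice.

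The price is that the multipliers must be small. We arranged this by placing the binary choices at widely separated scales, so our polygons are very far from regular. The lifts also have high rank at most vertices, as they must by~\cite{Bhardwaj}. In particular, our method does not improve the bounds $\Omega(\sqrt{\log N})$ and $O(\log N)$ for the most natural example.

\begin{problem}
Does the regular $N$-gon have a semidefinite lift of size $o(\log N)$?
\end{problem}

\end{document}
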